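\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ap}{\mathrm{ap}}

\title[The automorphism group of a shift of subcubic growth]{The automorphism group of a shift of subcubic growth is amenable, and the exponent is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a subshift with word complexity $P_X(n)$. We prove that $\Aut(X)$ is amenable whenever $\liminf P_X(n)/n^3=0$, and we construct a subshift of complexity at most $n^{3+o(1)}$ whose automorphism group is not amenable. Thus zero entropy does not imply amenability in general. We show that it does for minimal shifts, as conjectured by Cyr and Kra.
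\end{abstract}

\maketitle

\section{Complexity and amenability of the automorphism group}

Let $(X,\sigma)$ be a subshift over a finite alphabet, let $P_X(n)$ be the number of its words of length $n$, and let $\Aut(X)$ be the group of homeomorphisms of $X$ commuting with $\sigma$. This group is countable, and for a nontrivial mixing shift of finite type it contains nonabelian free groups~\cite{BLR}. Slow growth of $P_X$ rules this out. Cyr and Kra~\cite{CK} proved that $\Aut(X)$ is amenable if $P_X(n)=o(n^2/\log^2n)$, and suggested that zero entropy alone might suffice. Pavlov and Schmieding~\cite{PS} weakened the hypothesis to $P_X(n)=o(n^2/\log n)$, which is the best general result known to us.

Both proofs obtain amenability from a subexponential bound on a count of automorphisms of given range. At quadratic complexity the group can already have exponential growth: an example of Salo and Schraudner, described in~\cite{CK}, has $P_X(n)=(n+1)^2$ and a free semigroup of rank two in $\Aut(X)$. We show that amenability nevertheless persists for a further power of $n$.

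\begin{theorem}\label{th:main}
If $(X,\sigma)$ is a subshift with $\liminf_{n\to\infty}P_X(n)/n^3=0$, then $\Aut(X)$ is amenable.
\end{theorem}

The exponent cannot be increased, and in particular the suggestion about zero entropy is false.

\begin{theorem}\label{th:example}
There exist a subshift $(X,\sigma)$ and a constant $C$ such that $P_X(n)\le n^3e^{C\sqrt{\log n}}$ for all $n\ge2$ and $\Aut(X)$ is not amenable.
\end{theorem}

So a bound $P_X(n)=O(n^d)$ forces amenability for every $d<3$ and for no $d>3$. We do not settle the range between the two theorems, which includes complexity of order exactly $n^3$.

Minimal shifts behave differently. For these, Cyr and Kra~\cite{CK2} proved amenability when $\log P_X(n)=o(n^\beta)$ for some $\beta<1/2$. They conjectured that zero entropy is enough (see~\cite{FT}), and Frisch and Tamuz~\cite{FT} showed that it implies soficity. The simplest case of our method proves the conjecture.

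\begin{theorem}\label{th:minimal}
If $(X,\sigma)$ is a minimal subshift of zero entropy, then $\Aut(X)$ is amenable.
\end{theorem}

Our results also apply to the topological full group $[[Y]]$ of a subshift $Y$. Matte Bon~\cite{MB} proved that $[[Y]]$ is amenable, and even Liouville, if $P_Y(n)=o(n^2/\log^2n)$ and $Y$ has no isolated periodic points. He asked how slowly $P_Y$ can grow when $[[Y]]$ is not amenable, noting that no zero entropy example was known. We determine the exponent.

\begin{corollary}\label{cor:full}
If $\liminf P_Y(n)/n^2=0$, then $[[Y]]$ is amenable. There is a subshift $Y$ without periodic points such that $P_Y(n)\le n^2e^{C\sqrt{\log n}}$ for all $n\geq 2$ and $[[Y]]$ is not amenable.
\end{corollary}

The proof of Theorem~\ref{th:main} builds on two ideas of~\cite{CK}: one exhausts $X$ by forbidding one word at a time, and automorphisms of small range that preserve these words generate a finite group. The new step is to choose the words at random. About $P_X(n)/n$ words of length at most $n$ are needed. An automorphism of bounded range changes the law of each choice by about $1/n$ in Hellinger distance, and the squares of these errors add, for a total of $P_X(n)/n^3$. Slowly varying product vectors were used in a similar spirit by Juschenko and Monod~\cite{JM}, and the almost invariance of counting measure on words is the basis of~\cite{FT}.

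For Theorem~\ref{th:example}, we start with van Douwen's free products in full groups~\cite{vD} and repeatedly lower the complexity by substitutions. Each substitution dilutes the spectral gap, and we restore it by acting on many copies of the previous system at once. This step uses commutators as logical gates, as in Barrington~\cite{B}, and small-bias sets~\cite{NN}. It is related to the constructions of expanders from semidirect and wreath products in~\cite{ALW,RSW}. Passing from full groups to automorphism groups by adding a single marked particle is a known device, and the same one-particle shift underlies the example of Salo and Schraudner.

\section{Background}

\subsection{Subshifts}
A \emph{subshift} is a closed subset $Z\subset\mathcal A^\Z$, with $\mathcal A$ finite, that is invariant under the shift $(\sigma x)_i=x_{i+1}$ and its inverse. We allow $Z=\varnothing$. The set of words occurring in $Z$ is $\Lang(Z)$. For $k\ge0$, a \emph{$k$-cylinder of $Z$} is a nonempty set of the form $\{x\in Z\colon x_{[-k,k]}=w\}$. The same set may be a $k$-cylinder for several values of $k$, and these values form an interval. For $U\subset Z$ relatively open, put
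$$Z(U)=\{x\in Z\colon\sigma^jx\notin U\text{ for all }j\in\Z\}.$$
We write $Z^{\ap}$ for the closure of the set of aperiodic points of $Z$. Both $Z(U)$ and $Z^{\ap}$ are subshifts.

\subsection{Complexity}
Let $p_Z(k)=P_Z(2k+1)$, which is the number of $k$-cylinders of $Z$. Zero entropy means that $\log P_Z(n)=o(n)$. By the Morse--Hedlund Theorem~\cite{MH}, an aperiodic point contains at least $n+1$ words of length $n$.

\subsection{The automorphism group}
A shift-commuting map $g$ has \emph{range $R$} if $(gx)_0$ is determined by $x_{[-R,R]}$. Every automorphism has some range~\cite{H}, and only finitely many have a given range. Let $\Aut_R(X)$ be the set of automorphisms $g$ such that $g$ and $g^{-1}$ have range $R$. For $g\in\Aut(X)$ and a subshift $Z\subset X$, we have $g(Z(U))=(gZ)(gU)$ and $g(Z^{\ap})=(gZ)^{\ap}$.

The \emph{topological full group} $[[Y]]$ consists of the homeomorphisms of $Y$ of the form $y\mapsto\sigma^{k(y)}y$ with $k\colon Y\to\Z$ continuous.

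\subsection{Amenability}
A countable group is amenable if and only if its finitely generated subgroups are, and amenability passes to subgroups and quotients. A group $G$ acts on $\ell^2(G)$ by left translation. If $G$ is generated by a finite set $S$, then it is amenable if and only if for every $\varepsilon>0$ there is a unit vector $f\in\ell^2(G)$ with $\|sf-f\|<\varepsilon$ for all $s\in S$ (see~\cite[Appendix G]{BHV}).

\section{Technical lemmas}

In this section and the next, we fix a subshift $X$, an integer $R\ge1$ and a nonempty finite symmetric set $S\subset\Aut_R(X)$. We put $G=\langle S\rangle$, and $Z$ always denotes a subshift of $X$.

The first lemma is a form of \cite[Lemma 4]{CK}.

\begin{lemma}\label{lem:remove}
If $Z=Z^{\ap}$, $U$ is a $k$-cylinder of $Z$ and $\ell\ge k$, then $p_{Z(U)}(\ell)\le p_Z(\ell)-2(\ell-k)$.
\end{lemma}

\begin{proof}
Let $w$ be the word defining $U$ and let $x\in U$ be aperiodic. It suffices to find $2(\ell-k)$ words of length $2\ell+1$ in $x$ that contain $w$. If all words of this length in $x$ contain $w$, use the Morse--Hedlund Theorem. Otherwise there is an occurrence of $w$ such that on one side, say the right, no other occurrence starts within $2(\ell-k)$ positions of its start. The $2(\ell-k)+1$ windows of length $2\ell+1$ containing this occurrence are distinguished by the position of their last occurrence of $w$.
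\end{proof}

\begin{lemma}\label{lem:periodic}
A cylinder of $Z$ that contains no aperiodic point is finite.
\end{lemma}

\begin{proof}
Suppose that such a $k$-cylinder $U$ is infinite. It has an accumulation point $y\in U$, of period $p$ say. Choose $x^{(n)}\ne y$ agreeing with $y$ on $[-n,n]$. By symmetry we may assume that infinitely many $x^{(n)}$ differ from $y$ at a positive coordinate. Shift each of these by a multiple of $p$ so that the first such difference lies in $(k,k+p]$, and take a limit. We obtain $z\in U$ with $z\neq y$ that agrees with $y$ on $(-\infty,k]$. Such a point is aperiodic, a contradiction.
\end{proof}

Next we put weights on cylinders. Given integers $R\le a<b$, define a finitely supported function on the subsets of $X$ by
$$F_Z(U)=\#\{k\in[a,b]\colon U\text{ is a $k$-cylinder of }Z\}.$$
Norms of such functions are $\ell^2$ norms.

\begin{lemma}\label{lem:weights}
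If $p_Z(b+R)\le m$, where $m>0$, then for every $s\in S$,
$$\|F_Z\|^2\ge\frac{(b-a)^2p_Z(a)^2}{2m}\qquad\text{and}\qquad\sum_U\bigl(F_{sZ}(sU)-F_Z(U)\bigr)^2\le16R^2m.$$
\end{lemma}

\begin{proof}
Any two sets in the support of $F_Z$ are nested or disjoint, and each is a union of $b$-cylinders. So this support has at most $2p_Z(b)\le2m$ elements. The same bound holds for $F_{sZ}$, since $p_{sZ}(b)\le p_Z(b+R)$. As $\sum_UF_Z(U)=\sum_{k=a}^bp_Z(k)\ge(b-a)p_Z(a)$, the first inequality follows from Cauchy--Schwarz.

Suppose that $U$ is both a $(k-R)$-cylinder and a $(k+R)$-cylinder of $Z$. Then all points of $sU$ agree on $[-k,k]$. If $z\in sZ$ agrees with them there, then $s^{-1}z$ agrees with the points of $U$ on $[-k+R,k-R]$, and so $z\in sU$. Hence $sU$ is a $k$-cylinder of $sZ$. It follows that $F_{sZ}(sU)\ge F_Z(U)-2R$, and by symmetry $|F_{sZ}(sU)-F_Z(U)|\le2R$. The sum in the statement has at most $4m$ nonzero terms.
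\end{proof}

A \emph{chain} of length $M$ is a tuple $\omega=(U_1,\dots,U_M)$ such that, on setting
$$Z_0=X^{\ap},\qquad Z_i=\bigl(Z_{i-1}(U_i)\bigr)^{\ap},$$
each $U_i$ is either empty or a $k$-cylinder of $Z_{i-1}$ for some $k\ge R$. The chain is \emph{complete} if $Z_M=\varnothing$. The group $G$ acts on tuples of subsets of $X$. The image $g\omega$ of a chain need not be a chain, but the recursion applied to $g\omega$ produces the subshifts $gZ_i$.

Let $\Omega$ be a finite set of complete chains of length $M$, and let $\omega\in\Omega$. A word $s_T\cdots s_1$ over $S$ is \emph{admissible} if $s_j\cdots s_1\omega\in\Omega$ for all $j\le T$.

\begin{lemma}\label{lem:finite}
The elements of $G$ that fix $\omega$ and are represented by admissible words form a finite group $H$.
\end{lemma}

\begin{proof}
Join $\omega'$ to $s\omega'$ by an edge labeled $s$ whenever both lie in $\Omega$. Then $H$ is the image in $G$ of the fundamental group of this finite graph at $\omega$, so it is a finitely generated group. It preserves each $U_i$ and each $Z_i$. Say that $H$ is \emph{finite on} an invariant subshift if its elements have only finitely many restrictions to it. This holds for $Z_M=\varnothing$, and the following two steps, applied alternately, show that it holds for $X$.

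\smallskip
\noindent\textbf{Step 1.} \emph{If $Z$ is $H$-invariant and $H$ is finite on $Z^{\ap}$, then $H$ is finite on $Z$.}

The kernel $H_0$ of restriction to $Z^{\ap}$ has finite index, so it has a finite generating set, contained in some $\Aut_r(X)$. If a generator moves $x\in Z$, then some shift of $x$ lies in an $r$-cylinder of $Z$ disjoint from $Z^{\ap}$. By Lemma~\ref{lem:periodic}, these cylinders contain finitely many points in all, each of them periodic. Thus $H_0$ fixes every point of $Z$ outside a finite set, and so it is finite on $Z$.

\smallskip
\noindent\textbf{Step 2.} \emph{Let $Z=Z_{i-1}$ and $U=U_i$. If $H$ is finite on $Z(U)$, then $H$ is finite on $Z$.}

We may assume that $U$ is a $k$-cylinder. The kernel $H_0$ of restriction to $Z(U)$ has a finite symmetric generating set. Choose $T\ge1$ so that each generator is represented by an admissible word of length at most $T$, and put $r=RT$. By compactness there is $D$ such that if $x\in Z$ and $\sigma^jx\notin U$ for $|j|\le D$, then $x_{[-2r,2r]}\in\Lang(Z(U))$. In that case each generator leaves $x_{[-r,r]}$ unchanged.

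Call $q\in\Z$ a \emph{visit} of $x$ if $\sigma^qx\in U$, and call it \emph{quiet} if there is no visit within distance $D$. Applying an element of $H$ to $x$ changes neither its visits nor its quiet positions.

Let $x,x'\in Z$ agree on $[-3D-k-r,3D+k+r]$. Either $D$ is quiet or there is a visit in $[0,2D]$, and similarly on the left. So there are $q_-\in[-2D,0]$ and $q_+\in[0,2D]$, each of which is a visit for both points or quiet for both. Let $J=[q_--r_-,q_++r_+]$, where $r_\pm=R$ if $q_\pm$ is a visit and $r_\pm=r$ if it is quiet. We claim that $hx$ and $hx'$ agree on $J$ for all $h\in H_0$.

Suppose that $y=hx$ and $y'=hx'$ agree on $J$, and apply to both the admissible word of a generator $g$, one letter at a time. Write $g_j$ for the partial products. Each letter can destroy agreement only in the $R$ outermost positions at either end of the current interval. At an end where $q=q_\pm$ is a visit, nothing is lost. Indeed, $\sigma^qg_jy$ and $\sigma^qg_jy'$ both lie in $g_jU$, which is a nonempty entry of a chain in $\Omega$, so $g_jy$ and $g_jy'$ agree on $[q-R,q+R]$. At a quiet end at most $RT=r$ positions are lost in total. These are recovered after the last letter, since $g$ does not change coordinates within distance $r$ of a quiet position. Thus $gy$ and $gy'$ agree on $J$, and the claim follows by induction.

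Since $0\in J$, every element of $H_0$ has range $3D+k+r$ on $Z$. Hence $H_0$, and so $H$, is finite on $Z$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose that for every $\varepsilon>0$ there is a nonnegative unit vector $\varphi$, supported on a finite set of complete chains of the same length, with
$$\sum_\omega\varphi(\omega)\varphi(s\omega)\ge1-\varepsilon\qquad\text{for all }s\in S.$$
Then $G$ is amenable.
\end{lemma}

\begin{proof}
Let $\Omega$ be the support of $\varphi$, with the graph structure used above. Some connected component $\Omega_0$ satisfies
$$\frac1{|S|}\sum_{s\in S}\sum_{\omega'\in\Omega_0}\varphi(\omega')\varphi(s\omega')\ge(1-\varepsilon)\sum_{\omega'\in\Omega_0}\varphi(\omega')^2.$$
Fix $\omega\in\Omega_0$, and let $B\subset G$ be the set of elements represented by admissible words. The map $g\mapsto g\omega$ sends $B$ onto $\Omega_0$, and its fibers are left cosets of the finite group $H$ of Lemma~\ref{lem:finite}. Define $f(g)=\varphi(g\omega)$ for $g\in B$, and $f=0$ elsewhere. For $g\in B$ and $s\in S$ we have $f(sg)=\varphi(sg\omega)$, because $sg\in B$ exactly when $sg\omega\in\Omega$. Multiplying the inequality above by $|H|$ therefore gives
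$$\frac1{|S|}\sum_{s\in S}\langle sf,f\rangle\ge(1-\varepsilon)\|f\|^2.$$
Hence $\|sf-f\|^2\le2|S|\varepsilon\|f\|^2$ for every $s\in S$.
\end{proof}

\section{Amenability of $\Aut(X)$}

Every finitely generated subgroup of $\Aut(X)$ is of the form $G$ above, so it suffices to verify the hypothesis of Lemma~\ref{lem:criterion}. We begin with the minimal case, in which chains of length one are enough.

\begin{proof}[Proof of Theorem~\ref{th:minimal}]
We may assume that $X$ is infinite. Then $X^{\ap}=X$, and by minimality each $k$-cylinder with $k\ge R$ is by itself a complete chain. Fix $\ell\geq1$. Since the entropy is zero, there is $a\ge R$ with $p_X(a+\ell+R)\le2p_X(a)$. Lemma~\ref{lem:weights}, with $b=a+\ell$ and $m=2p_X(a)$, gives $\|F_X\|^2\ge\ell^2m/8$. So $\varphi=F_X/\|F_X\|$ satisfies
$$\sum_U\varphi(U)\varphi(sU)=1-\frac12\sum_U\bigl(\varphi(sU)-\varphi(U)\bigr)^2\ge1-\frac{64R^2}{\ell^2}.$$
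As $\ell$ is arbitrary, Lemma~\ref{lem:criterion} applies.
\end{proof}

In general, the complexity of the subshifts in a chain need not satisfy a doubling estimate at a fixed scale. We handle this by moving to a smaller scale each time the complexity has dropped by a large factor.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $\delta\in(0,1)$. Since $P_X$ is nondecreasing, the hypothesis provides a power $a_0$ of $4$ with $a_0\ge R^5$ and $p_X(4a_0)\le m_0:=\delta a_0^3$. Put
$$a_j=4^{-j}a_0,\qquad m_j=2^{-7j}m_0,$$
and let $J\ge0$ be least with $m_J\le8a_J$. For $j<J$ we have $2^{5j}<a_0^2$, and hence $a_j>a_0^{1/5}\ge R$. In particular $a_0,\dots,a_J$ are integers.

\smallskip
\noindent\textbf{The random chain.} We build a chain in phases $j=0,\dots,J-1$, where phase $j$ consists of $\lfloor m_j/a_j\rfloor$ steps. Let $M$ be the total number of steps. During phase $j$, write $a=a_j$ and $m=m_j$, define $F_Z$ using the interval $[a,2a]$, and put $\lambda=2^{-8}a\sqrt m$. For any subshift $Z\subset X$, define
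$$v_Z(U)=F_Z(U)\quad(U\ne\varnothing),\qquad v_Z(\varnothing)=\max\{0,\lambda-\|F_Z\|\}.$$
Then $\|v_Z\|\ge\lambda/\sqrt2$. Let $q_Z=v_Z/\|v_Z\|$. When the current subshift is $Z$, we choose the next entry of the chain to be $U$ with probability $q_Z(U)^2$. The square root of the resulting law is the finitely supported unit vector
$$\varphi(U_1,\dots,U_M)=\prod_{i=1}^Mq_{Z_{i-1}}(U_i),$$
where each factor is taken from the appropriate phase.

\smallskip
\noindent\textbf{Every chain in the support is complete.} We claim that once $j$ phases have been carried out, the current subshift satisfies $p_Z(4a_j)\le m_j$. This is true for $j=0$. Assume it for some $j<J$. The subshifts decrease, so throughout phase $j$ we have
\begin{equation}\label{eq:phase}
p_Z(2a+R)\le p_Z(4a)\le m.
\end{equation}
By Lemma~\ref{lem:remove}, each nonempty entry lowers $p_Z(4a)$ by at least $4a$. The phase has more than $m/(4a)$ steps, so one of its entries is empty. At that step $\|F_Z\|<\lambda$, and Lemma~\ref{lem:weights} gives
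$$p_Z(4a_{j+1})=p_Z(a)\le\frac{\sqrt{2m}\,\lambda}{a}<2^{-7}m=m_{j+1}.$$
This proves the claim. At the end, $p_{Z_M}(4a_J)\le8a_J$. By the Morse--Hedlund Theorem $Z_M$ has no aperiodic point, and since $Z_M=Z_M^{\ap}$ it is empty.

\smallskip
\noindent\textbf{Almost invariance.} Let $s\in S$, and let $Z$ occur with positive probability as the current subshift at a step of phase $j$. By \eqref{eq:phase} and Lemma~\ref{lem:weights}, the functions $F_Z$ and $U\mapsto F_{sZ}(sU)$ are at distance at most $4R\sqrt m$. Their norms differ by at most the same amount, so $v_Z$ and $U\mapsto v_{sZ}(sU)$ are at distance at most $4R\sqrt{2m}$. Nonzero vectors $v,v'$ satisfy $\bigl\|v/\|v\|-v'/\|v'\|\bigr\|\le2\|v-v'\|/\|v\|$. Hence $q_Z$ and $U\mapsto q_{sZ}(sU)$ are at distance at most $16R\sqrt m/\lambda=2^{12}R/a_j$, and so
\begin{equation}\label{eq:step}
\sum_Uq_Z(U)\,q_{sZ}(sU)\ge1-2^{23}R^2/a_j^2.
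\end{equation}
Now
$$\sum_\omega\varphi(\omega)\varphi(s\omega)=\sum_{U_1,\dots,U_M}\prod_{i=1}^Mq_{Z_{i-1}}(U_i)\,q_{sZ_{i-1}}(sU_i).$$
Sum over $U_M$, then over $U_{M-1}$, and so on, using \eqref{eq:step} each time. All terms are nonnegative, so we obtain
$$\sum_\omega\varphi(\omega)\varphi(s\omega)\ge1-2^{23}R^2\sum_{j<J}\frac{m_j}{a_j^3}=1-2^{23}R^2\delta\sum_{j<J}2^{-j}\ge1-2^{24}R^2\delta.$$
As $\delta$ is arbitrary, Lemma~\ref{lem:criterion} shows that $G$ is amenable.
\end{proof}

\section{Shifts of nearly cubic growth}

We now prove Theorem~\ref{th:example}. In this section $C$ and the constants implied by $O(\cdot)$ are absolute, and $C$ may change from line to line.

\subsection{A group that moves a particle}
Let $\B=\{0,1\}^4$. We view $y\in\B^\Z$ as four binary tracks $y^1,\dots,y^4$. Let $Q=\{1,\dots,6\}\times\{+,-\}$, and let $\kappa\in\Alt(Q)$ be the change of sign. For a nonempty subshift $Y\subset\B^\Z$ put $E_Y=Y\times\Z\times Q$. A point $(y,n,q)$ is thought of as a particle in state $q$ at site $n$ of $y$.

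For $V\subset Y\times\Z$ and $\pi\in\Alt(Q)$, let $\pi_V$ send $(y,n,q)$ to $(y,n,\pi q)$ if $(y,n)\in V$, and fix it otherwise. Put
$$V_0=Y\times\Z,\qquad V_r=\{(y,n)\colon y^r_n=1\}\quad(1\le r\le4).$$
Let $\rho$ exchange $(y,n,(u,+))$ and $(y,n+1,(u,-))$ for all $y,n,u$. Define $G(Y)$ to be the group of permutations of $E_Y$ generated by $\rho$ and the maps $\pi_{V_r}$, where $0\le r\le4$ and $\pi$ is an involution in $\Alt(Q)$. We list these generators as $s_1,\dots,s_d$, in a way that does not depend on $Y$. Each satisfies $s_k^2=1$. The element $t=\kappa_{V_0}\rho$ preserves states, and moves particles of sign $+$ one site to the right and particles of sign $-$ one site to the left.

\begin{lemma}\label{lem:base}
The group $G(\B^\Z)$ is not amenable.
\end{lemma}

\begin{proof}
This is van Douwen's argument~\cite{vD}. The groups $B_0=\langle\kappa_{V_1},\kappa_{V_2}\rangle$ and $B_1=t^{-1}\langle\kappa_{V_3},\kappa_{V_4}\rangle t$ are isomorphic to $(\Z/2\Z)^2$. Given $y$, put $z_{2n}=(y,2n,(1,-))$ and $z_{2n+1}=(y,2n,(1,+))$. An element of $B_{n\bmod2}$ either exchanges $z_n$ and $z_{n+1}$ or fixes both, and which of these occurs depends only on $y_n$. For a nontrivial element, some value of $y_n$ produces the exchange. So, given a nonempty alternating product of nontrivial elements of $B_0$ and $B_1$, we can choose $y$ so that, starting from $z_0$ or $z_1$, each factor increases the index by one. Thus $G(\B^\Z)$ contains $B_0*B_1$, which contains a nonabelian free group.
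\end{proof}

Let $\len(V)$ be the largest word length in $G(Y)$ of an element $\pi_V$ with $\pi\in\Alt(Q)$. It is infinite if some $\pi_V$ is not in $G(Y)$. Since involutions generate $\Alt(Q)$, we have $\len(V_r)=O(1)$. Write $V+j=\{(y,n+j)\colon(y,n)\in V\}$.

\begin{lemma}\label{lem:len}
We have $\len(V\cap W)\le C(\len V+\len W)$. If $L\ge1$, $J\subset[-L,L]$ and the sets $V+j$, $j\in J$, are pairwise disjoint, then
$$\len\Bigl(\bigcup_{j\in J}(V+j)\Bigr)\le C(L+|J|\len V).$$
\end{lemma}

\begin{proof}
The first assertion holds because $[\pi_V,\pi'_W]=[\pi,\pi']_{V\cap W}$ and $\Alt(Q)$ is a fixed finite perfect group. For the second, suppose first that $\pi$ fixes all states of sign $-$. Then $t^j\pi_Vt^{-j}=\pi_{V+j}$. In the product of these elements over $j\in J$, taken in increasing order, the powers of $t$ telescope, leaving a word of length at most $8L+|J|\len V$. Since $\Alt(Q)$ is simple, any of its elements is a product of boundedly many conjugates of such permutations $\pi$. Conjugation by $\xi\in\Alt(Q)$ is carried out by $\xi_{V_0}$, which has bounded length.
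\end{proof}

\subsection{The spectral gap}
We measure nonamenability in a way that behaves well under tensor powers.

\begin{lemma}\label{lem:proj}
For orthogonal projections $\Pi_1,\dots,\Pi_d$ on a nonzero Hilbert space, put
$$\gamma=1-\|\Pi_d\cdots\Pi_1\|^2,\qquad\Delta=\inf_{\|f\|=1}\max_k\|f-\Pi_kf\|^2.$$
Then $\Delta/d\le\gamma\le d^3\Delta$.
\end{lemma}

\begin{proof}
For a unit vector $f=f_0$, put $f_k=\Pi_kf_{k-1}$. Then $1-\|f_d\|^2=\sum_k\|f_k-f_{k-1}\|^2$. As $f_k$ is in the range of $\Pi_k$, we have $\|f-\Pi_kf\|^2\le\|f-f_k\|^2\le d(1-\|f_d\|^2)$, which gives the first inequality. Conversely, suppose that $\|f-\Pi_kf\|\le\varepsilon$ for all $k$. By induction $\|f-f_k\|\le k\varepsilon$, and so $\|f_k-f_{k-1}\|=\|(1-\Pi_k)f_{k-1}\|\le k\varepsilon$. This gives the second.
\end{proof}

Let $\gamma(Y)$ and $\Delta(Y)$ be these quantities for the projections $\Pi_k=(1+s_k)/2$ on $\ell^2(G(Y))$. Each of them vanishes exactly when $G(Y)$ is amenable.

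Let $K\ge1$ and let $L\ge\max\{4,K\}$ be even. For $0\le i<L$ and $0\le j<K$, define a substitution $\zeta_{i,j}$ of constant length $L$ on $\B$ as follows. The first three tracks of $x=\zeta_{i,j}(y)$ are the indicator functions of $L\Z$, $i+L\Z$ and $j+L\Z$. The fourth track stores $y$:
$$x^4_{mL+r-1}=y^r_m\qquad(m\in\Z,\ 1\le r\le4),$$
and it is $0$ at all other sites. Let $\T_{L,K}Y$ be the subshift consisting of all shifts of the points $\zeta_{i,j}(y)$, for all $i$, $j$ and $y\in Y$.

\begin{proposition}\label{prop:gap}
There is an absolute constant $c>0$ such that, for all $Y$, $K$ and $L$ as above,
$$\gamma(\T_{L,K}Y)\ge\frac c{L^2}\Bigl(1-(1-\gamma(Y))^{KL^2}\Bigr).$$
\end{proposition}

\begin{proof}
Put $Y'=\T_{L,K}Y$. Let $I$ be the set of triples $\iota=(i,j,p)$ with $0\le i,p<L$ and $0\le j<K$, and let $N=|I|=KL^2$. Each $\iota$ gives an injection
$$e_\iota\colon E_Y\to E_{Y'},\qquad e_\iota(y,m,q)=(\zeta_{i,j}(y),mL+p,q).$$
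Let $H$ be the subgroup of those $h\in G(Y')$ such that, for each $\iota$, there is $g_\iota\in G(Y)$ with $he_\iota=e_\iota g_\iota$. Then $\Psi(h)=(g_\iota)_{\iota\in I}$ defines a homomorphism $\Psi\colon H\to G(Y)^I$.

For a triple $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ of subsets of $\Z/L\Z$, put
$$I_\alpha=\{(i,j,p)\in I\colon p\in\alpha_1,\ p-i\in\alpha_2,\ p-j\in\alpha_3\}.$$
For a generator $s$, let $s^\alpha\in G(Y)^I$ equal $s$ in the coordinates belonging to $I_\alpha$, and $1$ in the others.

\smallskip
\noindent\textbf{Step 1.} \emph{Each $s^\alpha$ equals $\Psi(h)$ for some $h\in H$ of word length $O(L)$ in $G(Y')$.}

We work in $Y'\times\Z$ and represent residues by $0,\dots,L-1$. For $r=1,2,3$, the sets $V_r+p$ with $0\le p<L$ are disjoint. Put
$$W=\bigcap_{r=1}^3\bigcup_{p\in\alpha_r}(V_r+p),\qquad D_r=\bigcup_{p=0}^{L-1}\Bigl(\bigl(V_1\cap(V_4-(r-1))\bigr)+p\Bigr)\quad(1\le r\le4).$$
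By Lemma~\ref{lem:len}, each of $W$, $W+L/2$ and $W\cap D_r$ has $\len=O(L)$. The site $(\zeta_{i,j}(y),mL+p)$ lies in $W$ exactly when $(i,j,p)\in I_\alpha$, and it lies in $D_r$ exactly when $y^r_m=1$. So for $s=\pi_{V_0}$ we can take $h=\pi_W$, and for $s=\pi_{V_r}$ with $r\geq1$ we can take $h=\pi_{W\cap D_r}$. For $s=\rho$, take
$$h=t^{-L/2}\,\kappa_{W+L/2}\,t^{L/2}.$$
Since $W+L=W$, this element exchanges $(x,n,(u,+))$ and $(x,n+L,(u,-))$ when $(x,n)\in W$, and fixes all particles at sites outside $W$, as required.

\smallskip
\noindent\textbf{Step 2.} \emph{If $\alpha$ is chosen uniformly at random, then for $1\le k\le d$ and every $w\in\ell^2(G(Y)^I)=\ell^2(G(Y))^{\otimes N}$,}
\begin{equation}\label{eq:bias}
\mathbb E\,\|s_k^\alpha w-w\|^2\ge\tfrac12\|w-\Pi_k^{\otimes N}w\|^2.
\end{equation}

The $N$ copies of $s_k$, one in each coordinate, are commuting self-adjoint unitaries. Their joint eigenspaces are indexed by the set $A\subset I$ of coordinates with eigenvalue $-1$. The operator $\Pi_k^{\otimes N}$ is the projection onto the eigenspace $A=\varnothing$, and $s_k^\alpha$ acts on the eigenspace $A$ as the scalar $(-1)^{|A\cap I_\alpha|}$. The map $(i,j,p)\mapsto(p,p-i,p-j)$ from $I$ to $(\Z/L\Z)^3$ is injective. Therefore, for $A\ne\varnothing$, the parity of $|A\cap I_\alpha|$ is a nonzero trilinear form over $\mathbb F_2$ in the indicator vectors of $\alpha_1,\alpha_2,\alpha_3$. Such a form equals $1$ with probability at least $1/8$, as one sees by choosing the three vectors in turn. Summing over the eigenspaces gives \eqref{eq:bias}.

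\smallskip
\noindent\textbf{Step 3.} Let $f\in\ell^2(G(Y'))$ be a unit vector with $\|f-\Pi_kf\|\le\varepsilon$ for all $k$. Choose a representative $z$ in each coset $Hz$, and extend $\Psi$ to $G(Y')$ by $\Psi(hz)=\Psi(h)$. Then $\Psi(hg)=\Psi(h)\Psi(g)$ for all $h\in H$ and $g\in G(Y')$. Define a unit vector $w\in\ell^2(G(Y)^I)$ by
$$w(\xi)=\Bigl(\sum_{\Psi(g)=\xi}|f(g)|^2\Bigr)^{1/2}.$$
The triangle inequality on each fiber gives $\|\Psi(h)w-w\|\le\|hf-f\|$ for $h\in H$. By Step 1, $\|s_k^\alpha w-w\|=O(L\varepsilon)$ for all $k$ and $\alpha$. By Step 2, $\|w-\Pi_k^{\otimes N}w\|=O(L\varepsilon)$ for all $k$. Applying Lemma~\ref{lem:proj} to the projections $\Pi_k^{\otimes N}$, we obtain
$$1-(1-\gamma(Y))^N=1-\bigl\|(\Pi_d\cdots\Pi_1)^{\otimes N}\bigr\|^2=O(L^2\varepsilon^2).$$
Finally, let $\varepsilon^2$ decrease to $\Delta(Y')$, which is at most $d\,\gamma(Y')$.
\end{proof}

\subsection{The example}

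\begin{proof}[Proof of Theorem~\ref{th:example}]
With $c$ as in Proposition~\ref{prop:gap}, fix an integer $K\ge8/c$, and fix $k_0$ with $2^{k_0}\ge\max\{4,K\}$. For $k\ge k_0$, put $L_k=2^k$, $\T_k=\T_{L_k,K}$ and $\eta_k=c/(2L_k^2)$. For $m>k_0$, put
$$Y_m=\T_{k_0}\T_{k_0+1}\cdots\T_{m-1}(\B^\Z),\qquad Y=\bigcap_{m>k_0}Y_m.$$
The subshifts $Y_m$ are nonempty and decreasing, so $Y$ is a nonempty subshift.

We first show that $G(Y)$ is not amenable. If a subshift $Z$ satisfies $\gamma(Z)\ge\eta_{k+1}$, then $KL_k^2\gamma(Z)\ge Kc/8\ge1$, and Proposition~\ref{prop:gap} gives
$$\gamma(\T_kZ)\ge cL_k^{-2}(1-e^{-1})\ge\eta_k.$$
By Lemma~\ref{lem:base}, $\gamma(\B^\Z)\ge\eta_m$ for all large $m$. For these $m$, downward induction gives $\gamma(Y_m)\ge\eta_{k_0}$, and hence $\Delta(Y_m)\ge\eta_{k_0}/d^3$.

Whether a word of length $\ell$ in the generators acts trivially on $E_Z$ depends only on the words of length $2\ell+1$ in $\Lang(Z)$. By compactness, $Y_m$ and $Y$ have the same words of this length once $m$ is large. So any given ball in the labeled Cayley graph of $G(Y)$ coincides with the corresponding ball for $G(Y_m)$ when $m$ is large. The infimum defining $\Delta(Y)$ may be taken over finitely supported vectors, and it follows that $\Delta(Y)\ge\eta_{k_0}/d^3>0$. Thus $G(Y)$ is not amenable.

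Next we estimate the complexity. Put $\ell_m=L_{k_0}\cdots L_{m-1}$, with $\ell_{k_0}=1$. Each point of $Y_m$ is a shift of the image of a point of $\B^\Z$ under one of $K^{m-k_0}\ell_m$ substitutions of constant length $\ell_m$. A word of length $\ell_m$ in it is determined by the substitution, two letters of $\B$ and an offset. Hence $P_Y(\ell_m)\le256K^m\ell_m^2$. Given $n\ge2$, let $m$ be least with $\ell_m\ge n$. Then $\ell_m\le2^mn$ and $m=O(\sqrt{\log n})$, and so
\begin{equation}\label{eq:PY}
P_Y(n)\le256(4K)^mn^2\le n^2e^{C\sqrt{\log n}}.
\end{equation}

Finally, let $Z_Q$ be the subshift of all sequences over $Q\cup\{0\}$ with at most one nonzero symbol, and put $X=Y\times Z_Q$. Then $P_X(n)=(12n+1)P_Y(n)$, which satisfies the required bound. The points of $X$ whose second component is nonzero are naturally identified with $E_Y$. Extend each generator of $G(Y)$ to $X$ by letting it fix all other points. The extension commutes with the shift, has range $1$ and is its own inverse. So $G(Y)$ embeds in $\Aut(X)$, and $\Aut(X)$ is not amenable.
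\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
For any subshift $Y$, consider the group $\Gamma$ of bijections of $Y\times\Z$ of the form $(y,n)\mapsto(y,n+k(\sigma^ny))$, with $k\colon Y\to\Z$ continuous. It maps onto $[[Y]]$. Indeed, if $y\mapsto\sigma^{k(y)}y$ is a bijection, then $n\mapsto n+k(\sigma^ny)$ is a bijection of $\Z$ for each $y$, whether or not $y$ is periodic. As above, $\Gamma$ embeds in the automorphism group of the product of $Y$ with the shift of binary sequences containing at most one $1$. This product has complexity $(n+1)P_Y(n)$, so the first assertion follows from Theorem~\ref{th:main}.

For the second, let $Y$ be the subshift constructed in the previous proof. Every period of $\zeta_{i,j}(y)$ is $L$ times a period of $y$. Thus a period of a point of $Y$ would be divisible by every $\ell_m$, and so $Y$ has no periodic points. The quotient of $E_Y$ by the shift is $Y\times Q$, and $G(Y)$ acts on it faithfully because $Y$ has no periodic points. After ordering $Q$, we may regard $Y\times Q$ as the tower of constant height $12$ over $Y$. This tower is conjugate to a subshift without periodic points whose complexity is at most $12P_Y(n)$, and each generator of $G(Y)$ is locally a power of its shift. Its topological full group therefore contains $G(Y)$, and \eqref{eq:PY} gives the complexity bound.
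\end{proof}

\end{document}
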